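# Splitting vector bundles of odd rank: a negative answer to a question of Bhatwadekar and Sridharan

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhatwadekar and Sridharan asked whether a vector bundle of odd rank $d$ on a smooth affine $d$-fold splits off a trivial line bundle whenever its top Chern class vanishes. We show that the answer is no for every odd $d\ge 3$. There are counterexamples over every global field of characteristic not $2$ and over $\mathbb C(s,t)$, and all their Chern classes vanish. Over a perfect non-real field $k$ of characteristic not $2$, the answer is yes exactly when $\operatorname{cd}_2k\le 1$. We also show that each higher obstruction of Asok and Fasel occurs as the first nonzero one, in every dimension $d\geq 3$. This follows from a universality theorem for Chow–Witt groups of zero-cycles.

## 1. Introduction

All fields have characteristic different from $2$. Let $X$ be a smooth affine variety of dimension $d$ over a field $k$, and let $E$ be a vector bundle of rank $d$ on $X$. We say that $E$ *splits* if $E\cong E'\oplus\mathcal O_X$, or equivalently if $E$ has a nowhere vanishing section.

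If $E$ splits, then $c_d(E)=0$ in $CH^d(X)$. The converse fails for even $d$, as the tangent bundle of the real sphere shows. See [AnF] for recent results on other quadrics. For odd $d$, Bhatwadekar and Sridharan asked the following.

**Question** ([BS, Question 7.12]; see also [AF1, §1] and [HW, §9]). *If $d$ is odd and $c_d(E)=0$, does $E$ split?*

They phrased the hypothesis in the weak Euler class group. For $k$ infinite and $d\geq 2$, this group is $CH^d(X)$ by [AF2], so the two formulations agree.

### Previous results

The answer is yes in the following cases:

- $k$ is algebraically closed (Murthy [Mu]);
- $k=\mathbb R$ (Bhatwadekar, Das and Mandal [BDM, Theorem 4.30]);
- $k$ is perfect and $\operatorname{cd}_2k\le1$ (Asok and Fasel [AF1]).

Hornbostel and Wendt [HW, §9] give further sufficient conditions. Sridharan [Sr] showed that for odd $d$, a bundle with trivial determinant splits if it has the same class in $K_0$ as a bundle that splits. To my knowledge, no counterexample was known over any field.

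Over a perfect field, Morel [Mo] proved that $E$ splits if and only if its Euler class $e(E)\in\widetilde{CH}{}^d(X,\det E^\vee)$ vanishes. Asok and Fasel [AF1] filtered this group by powers of the fundamental ideal. This breaks $e(E)$ into successive obstructions
$$\Psi^0(E)=c_d(E),\quad \Psi^1(E),\quad \Psi^2(E),\ \dots$$
They showed that only the $\Psi^r$ with $r<\operatorname{cd}_2k$ are needed in addition to $c_d$. The Question asks whether the obstructions after $\Psi^0$ always vanish in odd rank, which they considered unlikely.

### Results

Fix $d\ge3$. Let $m$ be the largest power of $2$ dividing $(d-1)!$, and let $\kappa$ be the largest power of $2$ that is at most $d$. Put $n_d=2m\kappa$. For example, $n_3=8$.

**Theorem A.** *Suppose that there are $a,b\in k^\times$ with*
$$\tfrac{n_d}{2}\,\{a,b\}\notin n_d\,K_2(k).\tag{$*$}$$
*Then there are a smooth, geometrically integral, affine $d$-fold $X$ over $k$ and a rank $d$ vector bundle $E$ on $X$ such that*

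1. *$\det E$ is trivial and $c_i(E)=0$ in $CH^i(X)$ for all $i>0$;*
2. *$E$ does not split.*

*If $k$ is perfect, then $\Psi^1(E)\neq0$.*

Condition $(*)$ holds for every $d$ in each of the following cases.

- **$k$ is a global field.** Choose a finite place whose residue field has order $\equiv1 \pmod {n_d}$. Let $a$ be a uniformizer, and let $b$ lift a generator of the multiplicative group of the residue field. The tame symbol proves $(*)$. For $k=\mathbb Q$ and $d=3$, one can take $a=17$ and $b=3$.
- **$k=k_0(s,t)$ for any field $k_0$.** An iterated residue $K_2(k)\to\mathbb Z$ sends $\{s,t\}$ to $\pm1$.

So the Question has a negative answer in every odd dimension $d\geq3$, already over $\mathbb Q$. For non-real fields we get a complete answer.

**Corollary B.** *Let $k$ be perfect and not formally real, and let $d\ge3$. The following are equivalent.*

1. *Every rank $d$ bundle with $c_d=0$ on a smooth affine $k$-scheme of dimension $d$ splits.*
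2. *Every such bundle with $c_1=\dots=c_d=0$ splits.*
3. *$\operatorname{cd}_2k\le1$.*

One might hope to repair the Question by adding $\Psi^1$, or some fixed finite set of the $\Psi^r$, to the hypothesis. This is impossible, even for threefolds.

**Theorem C.** *For all $d\ge3$ and $r\ge1$, there is a rank $d$ bundle $E$ on a smooth affine $d$-fold over $\mathbb C(t_1,\dots,t_{r+2})$, with trivial determinant and vanishing Chern classes, such that*
$$\Psi^0(E)=\dots=\Psi^{r-1}(E)=0,\qquad \Psi^r(E)\ne0 .$$

Theorem C follows from the next result. Write $I\subset GW(k)$ for the ideal of virtual forms of rank zero, and $\mathrm{Fil}^r$ for the Asok–Fasel filtration.

**Theorem D.** *Let $k$ be a field containing $\mathbb C$, and let $d\ge3$. Let $M$ be a finitely presented $GW(k)$-module killed by a positive integer. Then $M$ is a direct summand of $\widetilde{CH}{}^d(X)$ for some smooth, geometrically integral, affine $d$-fold $X$ over $k(u,s)$.*

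*More precisely, there are $GW(k)$-linear maps*
$$M\xrightarrow{\ \iota\ }\widetilde{CH}{}^d(X)\xrightarrow{\ \rho\ }M$$
*with $\rho\iota=\mathrm{id}$ and $\rho(\mathrm{Fil}^r)\subset I^rM$ for all $r$. Given finitely many generators of $M$, we can arrange that the image of each in $CH^d(X)$ is a difference of two distinct rational points.*

By [AF2], $\widetilde{CH}{}^d(X)$ is the Euler class group of $X$, so Theorem D applies to Euler class groups as well.

### Method

In odd rank the Euler class maps to zero in Witt cohomology [Le], so invariants that factor through Witt cohomology cannot detect it. Our Euler classes are hyperbolic images of $2$-torsion zero-cycles. For Theorem A we detect them by a refinement of the discriminant, with values in $k^\times/k^{\times 2m}$, which exists when the twisting line bundle is $m$-torsion.

The use of torsion line bundles was suggested by the Chow–Witt rings of $B\mu_n$, computed by Di Lorenzo and Mantovani (see [La]). To pass to an affine variety we remove a hypersurface whose points have large residue fields, an idea that goes back to Mohan Kumar [MK].

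## 2. Quadratic zero-cycles

We recall standard facts from [Mo], [Fa] and [Fe]. In this section $k$ is perfect.

The Milnor–Witt ring $K^{MW}_*(F)$ of a field $F$ is generated by symbols $[a]$ of degree $1$ and an element $\eta$ of degree $-1$. We have $K_0^{MW}=GW$ and $K^{MW}_*/\eta=K^M_*$. Put $\langle a\rangle=1+\eta[a]$ and $h=1+\langle-1\rangle$. Then
$$[ab]=[a]+\langle a\rangle[b],\qquad [a^{2j}]=jh[a],\qquad \langle a\rangle h=h .$$
A discrete valuation with uniformizer $t$ has a residue map $\partial$, which lifts the residue in Milnor $K$-theory. It commutes with $\eta$ and satisfies
$$\partial[t]=1,\qquad \partial([c]\psi)=-\langle-1\rangle[\bar c]\,\partial\psi\quad\text{for a unit }c .$$
Transfers preserve the subgroups $I^r\cdot K_j^{MW}$ for $j=0,1$. Residues map $I^r\cdot K_1^{MW}$ into $I^r$.

Let $V$ be a quasi-projective $k$-scheme, possibly singular, with a line bundle $L$. The Rost–Schmid complex has terms
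$$C_i(V,L)=\bigoplus_{x\in V,\ \dim\overline{\{x\}}=i}K_i^{MW}\big(k(x),\,\omega_{k(x)/k}\otimes L_x\big).$$
In a twisted group, $\psi\otimes c\tau=\langle c\rangle\psi\otimes\tau$. Put
$$A_0(V,L)=\operatorname{coker}\big(\partial:C_1(V,L)\to C_0(V,L)\big).$$
Up to isomorphism, this group depends only on the class of $L$ modulo squares. We use the following properties.

**(F1) Pushforward and reciprocity.** Proper morphisms induce pushforwards, given on $C_0$ by the trace-form transfers $\operatorname{Tr}$. On a smooth projective curve $C$,
$$\sum_{c\in C}\operatorname{Tr}_{k(c)/k}\partial_c\psi=0\qquad\text{for all }\psi\in K_j^{MW}(k(C),\omega).$$
The pushforward $\deg:A_0(\mathbb P^1,\mathcal O)\to GW(k)$ is an isomorphism.

**(F2) Localization.** If $D\subset V$ is closed, then $C_*(V\smallsetminus D,L)=C_*(V,L)/C_*(D,L)$.

**(F3) Rank and hyperbolic maps.** There are maps $\operatorname{rk}:A_0(V,L)\to CH_0(V)$ and $\operatorname{hyp}:CH_0(V)\to A_0(V,L)$. The second sends a point $x$ to $h\cdot x$. We have $\operatorname{hyp}(\operatorname{rk}\xi)=h\xi$.

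**(F4) Chow–Witt groups.** If $X$ is smooth of dimension $d$, then $\widetilde{CH}{}^d(X)=A_0(X,\omega_X^{-1})$. Let $\mathrm{Fil}^rA_0(V,L)$ be the subgroup generated by cycles with coefficients in the ideals $I^r(k(x))$. For $r\ge1$, the group $\mathrm{Fil}^r\widetilde{CH}{}^d(X)$ is the image of $H^d(X,\mathbf I^{d+r})$, so this is the filtration of [AF1]. If $e(E)\in\mathrm{Fil}^r$, then $\Psi^r(E)$ is its class in $\mathrm{Fil}^r/\mathrm{Fil}^{r+1}$.

**(F5) Euler classes.** The class $e(E)$ is the pullback of the Thom class along any section. So it vanishes if $E$ splits. For a section with isolated zeros, it is a sum of local contributions. Where the section has coordinates $(f_1,\dots,f_d)$, the contribution is the product of the divisor classes $\partial[f_i]$, taken with supports.

## 3. Two constructions

The first construction turns a torsion zero-cycle into a vector bundle. It uses a theorem of Boratyński [Bo], in the form given by Murthy [Mu, Theorem 2.2]:

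> Let $A$ be a noetherian ring and $\mathfrak a$ a local complete intersection ideal of height $d$. Suppose that $f_1,\dots,f_d\in\mathfrak a$ give a basis of $\mathfrak a/\mathfrak a^2$ over $A/\mathfrak a$. Then $(f_1,\dots,f_{d-1})+\mathfrak a^{(d-1)!}$ is a quotient of a projective module $P$ of rank $d$ with $[P]-[A^d]=\pm[A/\mathfrak a]$ in $K_0(A)$.

From now on $l=(d-1)!$. This number is even because $d\geq3$.

**Lemma 3.1.** *Let $X$ be a smooth affine $d$-fold over an infinite field $k$. Let $v\neq w$ be rational points such that $z=[v]-[w]$ satisfies $lz=0$ in $CH^d(X)$. Then there is a rank $d$ bundle $E$ on $X$, with trivial determinant and vanishing Chern classes, such that over the perfect closure of $k$*
$$e(E)=\tfrac l2\operatorname{hyp}(z).$$

*Proof.* Embed $X=\operatorname{Spec}A$ in an affine space. Consider the polynomials of degree at most $2$ that vanish at $w$. They surject onto $\mathfrak m_w/\mathfrak m_w^2$, and onto $\mathcal O_x/\mathfrak m_x^2$ at every geometric point $x\neq w$. By Bertini's theorem, $d$ general such polynomials cut out a finite étale scheme $\{w\}\sqcup Z'$ that misses $v$. The class of this scheme is zero, so $Z=\{v\}\sqcup Z'$ has class $z$.

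Let $\mathfrak a$ be the ideal of $Z$. Choose $f_1,\dots,f_d\in\mathfrak a$ giving a basis of $\mathfrak a/\mathfrak a^2$. The quoted theorem gives a surjection
$$P\to J=(f_1,\dots,f_{d-1})+\mathfrak a^l .$$
This is a section of $E=P^\vee$ whose zero scheme is $V(J)$.

The bundle $E$ is stably trivial on $X\smallsetminus Z$, and removing $Z$ does not change $CH^i$ for $i<d$. Hence $c_i(E)=0$ for $0<i<d$. In particular $\det E$ is trivial. At $x\in Z$ we have $J_x=(f_1,\dots,f_{d-1},f_d^{\,l})$. Therefore
$$c_d(E)=[V(J)]=lz=0 .$$

These $d$ generators of $J_x$ form a minimal generating set, so they lift to a basis of $P_x$. By (F5), the contribution of $x$ to $e(E)$ is computed on the smooth curve germ $f_1=\dots=f_{d-1}=0$, on which $f_d$ is a uniformizer. It equals $\partial[f_d^{\,l}]=\frac l2h$. The choices of trivializations do not matter, since $\langle c\rangle h=h$. Summing over $Z$ gives the formula. ∎

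The second construction gives hypersurfaces with large residue fields. For $a\in k^\times$ and $n$ invertible in $k$, put
$$\Phi_{n,a}(x_0,\dots,x_N)=\prod_{\sigma^n=a}\big(x_0+x_1\sigma+\dots+x_N\sigma^N\big).$$
This is a nonzero form of degree $n$ with coefficients in $k$.

**Lemma 3.2.** *If $\Phi_{n,a}$ has a nontrivial zero over a field $F\supset k$, then $a^j\in F^{\times n}$ for some $1\le j\le N$.*

*Proof.* Some $\sigma$ with $\sigma^n=a$ is a root of a nonzero polynomial over $F$ of degree at most $N$. Take the norm of the equation $a=\sigma^n$ from $F(\sigma)$ to $F$. ∎

## 4. Proofs of Theorem A and Corollary B

### 4.1. A refined discriminant

In this subsection $k$ is perfect and $m$ is even. Let $C$ be a smooth projective curve over $k$. Let $L$ be a line bundle on $C$ with an isomorphism $\theta:L^{\otimes m}\to\mathcal O_C$.

The determinant is a homomorphism from the additive group $GW(F)$ to $F^\times/F^{\times2}$. For a finite extension $F/k$ with discriminant $\Delta_F$,
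$$\det(\operatorname{Tr}_{F/k}q)=\Delta_F^{\operatorname{rk}q}\cdot\operatorname{Nm}_{F/k}(\det q).\tag{1}$$
Up to sign, $\Delta_F$ is a norm from $F$. Indeed, it is $\pm\operatorname{Nm}_{F/k}(\varphi'(\alpha))$ for a primitive element $\alpha$ with minimal polynomial $\varphi$.

Let $c\in C$ be a closed point, $q\in GW(k(c))$, and $\tau$ a nonzero element of the fibre $L_c$. Define
$$\delta(q\otimes\tau)=\det\big(\operatorname{Tr}_{k(c)/k}q\big)^m\cdot\operatorname{Nm}_{k(c)/k}\big(\theta(\tau^{m})\big)^{\operatorname{rk}q}\ \in\ k^\times/k^{\times2m}.\tag{2}$$
The first factor makes sense because the determinant is defined modulo squares. Replacing $q$ by $\langle\gamma\rangle q$ multiplies (2) by $\operatorname{Nm}(\gamma)^{m\operatorname{rk}q}$, and so does replacing $\tau$ by $\gamma\tau$. Hence (2) defines a homomorphism on $C_0(C,L)$.

**Proposition 4.1.** *The map $\delta$ induces a homomorphism $A_0(C,L)\to k^\times/k^{\times2m}$ that is trivial on $\mathrm{Fil}^2$.*

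*Proof.* For a function $f$ and a divisor $B=\sum n_p\,p$ disjoint from $\operatorname{div}f$, write $f(B)=\prod\operatorname{Nm}_{k(p)/k}(f(p))^{n_p}$.

Let $\xi\in K_1^{MW}(k(C),\omega\otimes L)$, and let $f\in k(C)^\times$ be its image in Milnor $K$-theory. Choose a rational section $\nu$ of $L$ whose divisor $B=\sum n_p\,p$ avoids the finitely many points where $\partial_c\xi\ne0$. Since $\operatorname{rk}\partial_c\xi=\operatorname{ord}_cf$, the divisors $B$ and $\operatorname{div}f$ are disjoint. Write $\xi=\psi\otimes\nu$ and put $g=\theta(\nu^m)$. Then $\operatorname{div}g=mB$, and
$$\delta(\partial\xi)=\Big(\prod_{c\notin|B|}\det\operatorname{Tr}\partial_c\psi\Big)^m\cdot g(\operatorname{div}f).\tag{3}$$

Let $p\in|B|$, with uniformizer $t$. Since $\partial_p\xi=0$, we have $\psi=\langle t\rangle^{n_p}\psi_0$ with $\partial_p\psi_0=0$. If $n_p$ is even, then $\partial_p\psi=0$. If $n_p$ is odd, then
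$$\partial_p\psi=\eta\,\partial_p([t]\psi_0),$$
and $\partial_p([t]\psi_0)\in K_1^{MW}(k(p))$ lifts $f(p)$. In both cases $\partial_p\psi$ has rank $0$ and determinant $f(p)^{n_p}$.

By (1) and reciprocity (F1), the product in parentheses in (3) is therefore $f(B)$ modulo squares. Weil reciprocity gives
$$g(\operatorname{div}f)=f(\operatorname{div}g)=f(B)^m .$$
Hence $\delta(\partial\xi)=f(B)^{2m}$, which is trivial.

Finally, elements of $I^2$ have rank zero and trivial determinant. So $\delta$ is trivial on $\mathrm{Fil}^2$ by (1). ∎

### 4.2. Proof of Theorem A

Take $m$, $\kappa$ and $n=n_d=2m\kappa$ as in the introduction. Condition $(*)$ implies that $k$ is infinite and that $b\neq1$. Since $\frac n2\{a,b\}=m\{a^\kappa,b\}$, it also implies $a^\kappa\notin k^{\times n}$.

**The curve.** Let $C\subset\mathbb P^1\times\mathbb P^1$ be the smooth, geometrically integral curve
$$y^m=\frac{x(x-1)}{x-b}.$$
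The map $x:C\to\mathbb P^1$ has degree $m$. It is totally ramified over $0,1,b,\infty$, at rational points $p_0,p_1,p_b,p_\infty$. In particular,
$$\operatorname{div}x=m(p_0-p_\infty),\qquad \operatorname{div}\frac{x-b}{x-1}=m(p_b-p_1).$$
Let $L=\mathcal O(p_0-p_\infty)$, with its canonical rational section $\nu$. Define $\theta:L^{\otimes m}\cong\mathcal O_C$ by $\theta(\nu^m)=x$.

**The variety.** Put
$$W=\mathbb P\big(\mathcal O_C\oplus(L\otimes\omega_C)\big)\times(\mathbb P^1)^{d-2},$$
with projection $\pi:W\to C$. This is a smooth projective $d$-fold. By the formula for the canonical bundle of a ruled surface, $\omega_W\equiv\pi^*L$ modulo squares.

Choose a finite morphism $W\to\mathbb P^d$. Let $D\subset W$ be the preimage of the hypersurface $\Phi_{n,a}(x_0,\dots,x_d)=0$. Then $X=W\smallsetminus D$ is affine.

Let $F$ be the residue field of a point of $D$. By Lemma 3.2, the order of $a$ in $F^\times/F^{\times n}$ is at most $d$. This order is a power of $2$, so it divides $\kappa$. Thus
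$$a^\kappa\in F^{\times n}.\tag{4}$$
In particular, $D$ has no rational point.

**The bundle.** Choose a section of $\pi$, and let $v,w\in X(k)$ be the images of $p_b,p_1$. The class $z=[v]-[w]$ is killed by $m$, hence by $l$. Lemma 3.1 gives a bundle $E$ satisfying part 1 of the theorem.

**Nonvanishing.** It suffices to prove that $E$ does not split over the perfect closure of $k$. Condition $(*)$ persists there by a norm argument, since finite purely inseparable extensions have odd degree and $n$ is a power of $2$. So assume that $k$ is perfect.

Since $2m\kappa=n$, there is a homomorphism
$$\chi:k^\times/k^{\times2m}\to K_2(k)/n,\qquad c\mapsto\kappa\{a,c\}.$$
We claim that $\chi\delta\pi_*:A_0(W,\pi^*L)\to K_2(k)/n$ kills all cycles supported on $D$.

Consider a closed point of $D$ with residue field $F$, lying over $c\in C$. A cycle at this point has the form $q\otimes\tau$, with $q\in GW(F)$ and $\tau\in L_c$. By transitivity of transfers,
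$$\delta\pi_*(q\otimes\tau)=\det(\operatorname{Tr}_{F/k}q)^m\cdot\operatorname{Nm}_{F/k}\big(\theta(\tau^m)\big)^{\operatorname{rk}q}.$$
By (1), and because $m$ is even, this is the class of $\operatorname{Nm}_{F/k}(\gamma)$ for some $\gamma\in F^\times$. The projection formula and (4) give
$$\chi(\operatorname{Nm}_{F/k}\gamma)=\operatorname{Nm}_{F/k}\{a^\kappa,\gamma\}=0\quad\text{in }K_2(k)/n .$$
This proves the claim.

By (F2) and (F4), the map $\chi\delta\pi_*$ therefore descends to a homomorphism
$$\Theta:\widetilde{CH}{}^d(X)\cong A_0(X,\pi^*L)\longrightarrow K_2(k)/n ,$$
and $\Theta$ kills $\mathrm{Fil}^2$. Formula (2) gives $\delta(\operatorname{hyp}p_b)=b^2$ and $\delta(\operatorname{hyp}p_1)=1$. Since $l/m$ is odd,
$$\Theta(e(E))=\chi(b^{\,l})=\frac lm\cdot\frac n2\{a,b\}=\frac n2\{a,b\}\ne0 .$$
Hence $e(E)\notin\mathrm{Fil}^2$. So $E$ does not split, and $\Psi^1(E)\neq0$. ∎

### 4.3. Proof of Corollary B

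The implication 3 ⇒ 1 is proved in [AF1], and 1 ⇒ 2 is trivial. To prove 2 ⇒ 3, suppose that $\operatorname{cd}_2k\ge2$, and put $n=n_d$.

Since $k$ is not formally real, its absolute Galois group is torsion free. By Serre's theorem [Se], $\operatorname{cd}_2k(\mu_n)=\operatorname{cd}_2k\geq2$. So a Sylow pro-$2$ subgroup $S$ of the absolute Galois group of $k(\mu_n)$ has $H^2(S,\mathbb Z/2)\ne0$. It follows that $H^2(k',\mathbb Z/2)\neq0$ for some finite extension $k'$ of $k(\mu_n)$. By Merkurjev's theorem there is a nonsplit quaternion algebra $(a,b)$ over $k'$.

The symbol map $K_2(k')/n\to\operatorname{Br}(k')$ sends $\frac n2\{a,b\}$ to the class of this algebra. Thus $k'$ satisfies $(*)$. Theorem A gives a smooth affine $d$-fold over $k'$, which is also smooth over $k$. So statement 2 fails. ∎

## 5. Curves with prescribed relations

In §5 and §6 all fields contain $\mathbb C$. Then $\langle-1\rangle=1$, $h=2$ and $2I=0$. Also $[c^j]=j[c]$ for all $j\in\mathbb Z$. In particular, the class of $[c]$ in $K_1^{MW}/n$ depends only on $c$ modulo $n$-th powers.

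Fix $k$ and $M$ as in Theorem D, and an even integer $n>0$ with $nM=0$. Put $k_1=k(u)$. Let $\partial_u$ be the residue at $u=0$, and define
$$\operatorname{sp}_u:GW(k_1)\to GW(k),\qquad \operatorname{sp}_u(q)=\partial_u([u]q).$$
This map is $GW(k)$-linear, sends $1$ to $1$, and preserves the powers of $I$.

We first build a curve that realizes a single relation in $M$.

**Lemma 5.1.** *Let $\mu_1,\dots,\mu_N\in M$ and $\varepsilon_1,\dots,\varepsilon_N\in\{\pm1\}$, with $N>0$, satisfy*
$$\sum\varepsilon_i=0,\qquad\sum\varepsilon_i\mu_i=0 .$$
*Then there is a smooth projective curve $Y$ over $k_1$, with distinct rational points $w_1,\dots,w_N$, such that:*

1. *$\sum\varepsilon_iw_i=0$ in $A_0(Y,\mathcal O)$;*
2. *there is a $GW(k)$-linear map $\rho_Y:A_0(Y,\mathcal O)\to M$ with $\rho_Y(\mathrm{Fil}^r)\subset I^rM$ for all $r$, and $\rho_Y(q\,w_i)=\operatorname{sp}_u(q)\mu_i$ for all $q\in GW(k_1)$.*

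*Proof.* Choose distinct $a_1,\dots,a_N\in\mathbb C$. Let $Y$ be the smooth projective model of
$$u\,y^n=\prod_i(x-a_i)^{\varepsilon_i}.$$
The map $x:Y\to\mathbb P^1$ is totally ramified over $a_i$, at a rational point $w_i$. It is étale elsewhere, including over $\infty$, because $\sum\varepsilon_i=0$. The function $t_i=y^{\varepsilon_i}$ is a uniformizer at $w_i$, and
$$x-a_i=c_i\,u^{\varepsilon_i}\,t_i^{\,n}+\text{higher terms},\qquad c_i\in\mathbb C^\times.\tag{5}$$

For part 1 we compute the boundary of $[y]\otimes(u\,dx/y)$. Away from the $w_i$, the function $y$ is a unit and $dx$ has order $0$ or $-2$, so the residue vanishes. At $w_i$, equation (5) gives
$$u\,dx/y=n\,c_i\,u^{1+\varepsilon_i}\,t_i^{\,n-1-\varepsilon_i}(1+\cdots)\,dt_i .$$
In the completion, this is a square times $dt_i$. Since $[y]=\varepsilon_i[t_i]$, the residue at $w_i$ is $\varepsilon_i$. This proves part 1.

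For part 2, put $f_i=(x-a_i)/(x-a_1)$. Its divisor is divisible by $n$. So at each closed point $c$, the function $f_i$ is a unit times an $n$-th power. It therefore has a well-defined value $f_i(c)\in k_1(c)^\times/k_1(c)^{\times n}$. For $q\in GW(k_1(c))$, define
$$\rho_Y(q\,c)=\sum_i\varepsilon_i\;\partial_u\Big(\operatorname{Tr}_{k_1(c)/k_1}\big([f_i(c)]\,q\big)\Big)\,\mu_i .$$
This is well defined because $nM=0$. It is $GW(k)$-linear, and it lies in $I^rM$ when $q\in I^r$.

For $\psi\in K_1^{MW}(k_1(Y),\omega)$ and every closed point $c$, we have
$$[f_i(c)]\,\partial_c\psi\equiv-\partial_c([f_i]\psi)\pmod n .$$
Reciprocity for the elements $[f_i]\psi$ gives $\rho_Y(\partial\psi)=0$. So $\rho_Y$ is defined on $A_0(Y,\mathcal O)$.

Nonzero complex numbers are $n$-th powers. Hence (5) gives $f_i(w_j)=u^{\varepsilon_j(\delta_{ij}-\delta_{1j})}$, where $\delta_{ij}$ is the Kronecker symbol. Using $\sum\varepsilon_i\mu_i=0$, we obtain
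$$\rho_Y(q\,w_j)=\operatorname{sp}_u(q)\sum_i\varepsilon_i\varepsilon_j(\delta_{ij}-\delta_{1j})\mu_i=\operatorname{sp}_u(q)\,\mu_j .\qquad∎$$

We now glue such curves to realize a whole presentation.

**Proposition 5.2.** *Let $g_1,\dots,g_p$ generate $M$. There are a projective nodal curve $\Sigma$ over $k_1$, possibly disconnected, a line bundle $L$ on $\Sigma$, and $GW(k)$-linear maps*
$$M\xrightarrow{\ \iota_\Sigma\ }A_0(\Sigma,L)\xrightarrow{\ \rho_\Sigma\ }M$$
*with $\rho_\Sigma\iota_\Sigma=\mathrm{id}$ and $\rho_\Sigma(\mathrm{Fil}^r)\subset I^rM$. Each $\operatorname{rk}\iota_\Sigma(g_j)$ is a difference of two distinct rational points.*

*Proof.* Choose finitely many nonzero defining relations among the $g_j$. Write each as a formal sum
$$\sum_i\varepsilon_i\langle\lambda_i\rangle g_{j(i)},\qquad \varepsilon_i=\pm1,\quad\lambda_i\in k^\times .$$
Put $g_0=0$. For each term of the sum, append the term $-\varepsilon_i\langle\lambda_i\rangle g_0$. The enlarged relation has $\sum\varepsilon_i=0$. Apply Lemma 5.1 to it, with $\mu_i=\langle\lambda_i\rangle g_{j(i)}$. This gives one curve $Y$ for each relation.

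Take copies $B_0,\dots,B_p$ of $\mathbb P^1_{k_1}$. Form $\Sigma$ by gluing each marked point $w_i$ of each $Y$ to a rational point $w_i'$ of $B_{j(i)}$. Use a different point for each gluing. Define $L$ by gluing the trivial bundles on the components, identifying $1$ at $w_i$ with $\lambda_i$ at $w_i'$.

The group $C_1(\Sigma,L)$ is the direct sum of the groups $C_1$ of the components. Hence $A_0(\Sigma,L)$ is the quotient of
$$\bigoplus_YA_0(Y,\mathcal O)\ \oplus\ \bigoplus_jA_0(B_j,\mathcal O)$$
by the relations $q\,w_i=\langle\lambda_i\rangle q\,w_i'$ for $q\in GW(k_1)$.

Define $\rho_\Sigma$ to be $\rho_Y$ on each $Y$, and to be $\xi\mapsto\operatorname{sp}_u(\deg\xi)\,g_j$ on $B_j$. By part 2 of Lemma 5.1, these maps respect the gluing relations. They send $\mathrm{Fil}^r$ into $I^rM$.

By (F1), all rational points of $B_j$, taken with coefficient $1$, have the same class $v_j$. Part 1 of Lemma 5.1 gives
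$$\sum_i\varepsilon_i\langle\lambda_i\rangle v_{j(i)}=0$$
for each enlarged relation. This says that the elements $v_j-v_0$ satisfy the original relations. So $\iota_\Sigma(g_j)=v_j-v_0$ defines a map on $M$, and $\rho_\Sigma\iota_\Sigma(g_j)=g_j$. ∎

## 6. From curves to smooth affine varieties

We now transfer the group $A_0(\Sigma,L)/n$ to a smooth affine variety over $K=k_1(s)$. The variety is chosen so that, at $s=0$, every cycle specializes into $\Sigma$ up to a multiple of $n$. We need an approximate form of Lemma 3.2.

**Lemma 6.1.** *Let $F\supset K$ be complete for a discrete valuation that is trivial on $k_1$ and has $|s|<1$. Put $n'=n\cdot N!$. Suppose that $x_0,\dots,x_N\in F$ satisfy*
$$\max_i|x_i|=1,\qquad|\Phi_{n',s}(x_0,\dots,x_N)|\le|s|^{N+1}.$$
*Then $s\in F^{\times n}$.*

*Proof.* Put $f(T)=\sum x_iT^i$, and extend the absolute value to an algebraic closure of $F$. By hypothesis, some $\sigma$ with $\sigma^{n'}=s$ satisfies $|f(\sigma)|\le|\sigma|^{N+1}$.

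By Gauss's lemma, $f$ is a unit times a product of at most $N$ factors $\alpha T-\beta$ with $\max(|\alpha|,|\beta|)=1$. One of these factors must satisfy $|\alpha\sigma-\beta|<|\sigma|$. For this factor $|\beta|<1$, so $|\alpha|=1$. Thus the root $\gamma=\beta/\alpha$ of $f$ satisfies $|\gamma/\sigma-1|<1$.

It follows that $\gamma^{n'}/s$ is a unit of $F(\gamma)$ with residue $1$. By Hensel's lemma it is an $n'$-th power in $F(\gamma)$, and hence so is $s$. Taking norms gives $s^j=c^{n'}$ with $c\in F$ and $j=[F(\gamma):F]\le N$. Therefore $s=\zeta c^{n'/j}$ for a root of unity $\zeta\in\mathbb C$. Since $n$ divides $n'/j$, the lemma follows. ∎

We also use the following case of the Bertini theorem of Altman and Kleiman [AK]. Let $V$ be a smooth projective variety of dimension at least $3$ over an infinite field, and let $\Sigma\subset V$ be a nodal curve. Then in every sufficiently large degree, $V$ has a smooth hypersurface section containing $\Sigma$.

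**Proposition 6.2.** *Let $\Sigma$ be a projective nodal curve over $k_1$ with a line bundle $L$, and let $d\geq3$. There are a smooth, geometrically integral, affine $d$-fold $X$ over $K$ and $GW(k_1)$-linear maps*
$$A_0(\Sigma,L)\xrightarrow{\ i\ }\widetilde{CH}{}^d(X)\xrightarrow{\ \operatorname{sp}\ }A_0(\Sigma,L)/n$$
*that preserve the filtrations and whose composite is reduction modulo $n$. The map $i$ is induced by an embedding of $\Sigma_K$ in a compactification of $X$, under which $\Sigma(k_1)\subset X(K)$.*

*Proof.* **Step 1: construction of $X$.** Write $L$ as a difference of two very ample line bundles. This gives an embedding $\Sigma\subset Q=\mathbb P^a\times\mathbb P^a$ with $L=\mathcal O(1,-1)|_\Sigma$. We may take $a$ even and at least $d$. Write $L$ also for $\mathcal O(1,-1)$. Then $\omega_Q\equiv L$ modulo squares.

Give $Q$ its Segre embedding. Choose forms $G_0,\dots,G_N$ over $k_1$, all of one large degree, whose common zero set in $Q$ is $\Sigma$. By repeating forms or enlarging the ambient projective space, we may assume that this space is $\mathbb P^N$, with coordinates $x_0,\dots,x_N$.

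Put $n'=n\cdot N!$ and $\Phi=\Phi_{n',s}$. By [AK] there is a form $G'$ over $k_1$ of degree $n'\deg G_0$ that cuts out a smooth hypersurface of $Q$ containing $\Sigma$. Consider the hypersurface of $Q_K$ defined by
$$\Phi(G_0,\dots,G_N)+s^{N+1}G'=0.\tag{6}$$
It has even degree and contains $\Sigma_K$. The form $\Phi$ has degree at most $N$ in $s$. So after division by $s^{N+1}$, equation (6) specializes at $s=\infty$ to $G'=0$. Hence the hypersurface (6) is smooth.

Apply [AK] repeatedly, using hypersurfaces of even degree, to cut (6) down to a smooth $d$-fold $\overline X$ containing $\Sigma_K$. It is geometrically connected, being a complete intersection of ample divisors. By adjunction, $\omega_{\overline X}\equiv L$ modulo squares. Put
$$D=\overline X\cap\{\Phi(x_0,\dots,x_N)=0\},\qquad X=\overline X\smallsetminus D .$$
Then $X$ is affine and $\widetilde{CH}{}^d(X)\cong A_0(X,L)$. By Lemma 3.2, $D$ has no $K$-point.

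Define $i$ as base change to $K$, followed by pushforward to $\overline X$ and restriction to $X$.

**Step 2: specialization on $Q$.** There is a specialization map
$$\operatorname{sp}:C_*(Q_K,L)\to C_*(Q,L),\qquad\xi\mapsto\partial([s]\xi).$$
Here $\partial$ is the boundary map from the generic fibre of $Q\times\mathbb A^1\to\mathbb A^1$ to the fibre $s=0$. Multiplication by $[s]$ and the boundary map each commute with the differentials up to sign, so $\operatorname{sp}$ does too. This is Rost's construction [Ro]; see [Fe] for Milnor–Witt coefficients.

Explicitly, let $\xi$ be supported at $x\in Q_K$. The component of $\operatorname{sp}\xi$ at $y\in Q$ is a finite sum of transfers of residues $\partial_\nu([s]\xi)$. The $\nu$ are discrete valuations of $K(x)$, trivial on $k_1$, with centre $(y,0)$.

*If $s$ is an $n$-th power in the completion at $\nu$, then $\partial_\nu([s]\xi)$ is divisible by $n$.* Indeed, in that case $s=c^ns'$, where $c\in K(x)$ and $s'$ is a unit with residue $1$. Modulo $n$,
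$$\partial_\nu([s]\xi)\equiv\partial_\nu([s']\xi)=-[1]\,\partial_\nu\xi=0 .$$

**Step 3: specialization on $X$.** Scale the homogeneous coordinates of $x$ so that their largest absolute value at $\nu$ is $1$. Lemma 6.1 applies in each of two cases.

- Suppose that $x\in D$. Then $\Phi$ vanishes on the coordinates of $x$.
- Suppose that $x\in\overline X$ and $y\notin\Sigma$. Then $\max_j|G_j(x)|=1$ and $|G'(x)|\le1$. So (6) gives $|\Phi(G_0(x),\dots,G_N(x))|\le|s|^{N+1}$.

In both cases $s$ is an $n$-th power in the completion. By Step 2,
$$\operatorname{sp}C_*(D,L)\subset nC_*(Q,L),\qquad \operatorname{sp}C_*(\overline X,L)\subset C_*(\Sigma,L)+nC_*(Q,L).$$
In each degree, $C_*(\Sigma,L)$ is a direct summand of $C_*(Q,L)$. So $C_*(\Sigma,L)/n$ is a subcomplex of $C_*(Q,L)/n$. By (F2), we obtain a map
$$C_*(X,L)\to C_*(\Sigma,L)/n$$
that commutes with the differentials up to sign. It induces $\operatorname{sp}:A_0(X,L)\to A_0(\Sigma,L)/n$.

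This map is $GW(k_1)$-linear and preserves the filtration, by the properties of residues and transfers recalled in §2. For a cycle $\xi$ defined over $k_1$, we have $\partial([s]\xi_K)=\xi$. So $\operatorname{sp}\circ\, i$ is reduction modulo $n$. ∎

### Proof of Theorem D

Take $(\Sigma,L)$ from Proposition 5.2 and $X$ from Proposition 6.2. Since $nM=0$, the map $\rho_\Sigma$ factors through $A_0(\Sigma,L)/n$. The maps $\iota=i\circ\iota_\Sigma$ and $\rho=\rho_\Sigma\circ\operatorname{sp}$ have all the stated properties. ∎

### Proof of Theorem C

Let $k=\mathbb C(t_1,\dots,t_r)$, and put
$$\phi=\prod_{j=1}^r(\langle t_j\rangle-1)\in I^r .$$
Taking residues successively at $t_r,\dots,t_1$ shows that $\phi\notin I^{r+1}$. Consider the cyclic module
$$M=GW(k)/(l-\phi),\qquad l=(d-1)! .$$
Since $2\phi=0$, we have $2l=2(l-\phi)$, so $2lM=0$. Apply Theorem D to $M$ with the generator $1$. We obtain $X$ over $k(u,s)\cong\mathbb C(t_1,\dots,t_{r+2})$ and a class $\xi=\iota(1)$. This class satisfies
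$$l\xi=\phi\xi,$$
and $z=\operatorname{rk}\xi$ is a difference of two distinct rational points.

Taking ranks gives $lz=0$. Lemma 3.1 now gives a bundle $E$ with trivial determinant and vanishing Chern classes. By (F3) and the equality $h=2$,
$$e(E)=\tfrac l2\operatorname{hyp}(z)=l\xi=\phi\xi\in\mathrm{Fil}^r .$$
So $\Psi^j(E)=0$ for $j<r$.

Suppose that $e(E)\in\mathrm{Fil}^{r+1}$. Applying $\rho$ shows that the image of $\phi$ in $M$ lies in $I^{r+1}M$. So for some $q\in GW(k)$,
$$\phi-(l-\phi)q\in I^{r+1}.$$
Comparing ranks gives $q\in I$. Then $lq=0$, because $l$ is even, and $\phi q\in I^{r+1}$. Hence $\phi\in I^{r+1}$, a contradiction. Therefore $\Psi^r(E)\ne0$. ∎

## 7. Remarks

**Rank below the dimension.** The examples of Theorem A over $\mathbb C(s,t)$ and $\mathbb F_p(t)$ can be spread out. For every $d\ge3$, this gives non-split rank $d$ bundles with vanishing Chern classes on smooth affine $(d+2)$-folds over $\mathbb C$, and on smooth affine $(d+1)$-folds over $\mathbb F_p$ for odd $p$.

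**Real fields.** The proof of Corollary B also gives counterexamples over every formally real field $k$ with $\operatorname{cd}_2k(\sqrt{-1})\ge2$. This paper does not decide the Question over formally real fields with $\operatorname{cd}_2k(\sqrt{-1})=1$, such as $\mathbb R(t)$.

**Cohomological dimension.** By [AF1], $\Psi^r(E)\neq0$ with $r\geq1$ requires $\operatorname{cd}_2k\ge r+1$. Theorem A attains this bound for $r=1$. For $r\ge2$, the field in Theorem C has cohomological dimension $r+2$, and I do not know whether $r+1$ is possible in odd rank.
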